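\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\one}{\mathbf{1}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\dd}{\mathbf{d}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hg}{\hat{\mathfrak{g}}}
\newcommand{\tg}{\tilde{\mathfrak{g}}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\sltwo}{\mathfrak{sl}_{2}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{thm}{Theorem}[section]
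\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large \bf On irreducible integrable modules\\ for affine Lie algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify all irreducible integrable modules for an untwisted affine Lie
algebra $\hg$, with no condition on weight multiplicities and no truncation
condition. Each of them is the tensor product of an integrable highest or
lowest weight module with a finite-dimensional evaluation module. In
particular, those of level zero are finite-dimensional, and those of
nonnegative level automatically lie in the category $\CC$ studied by H.~Li.
We also obtain the corresponding result for the affine Lie algebra with the
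degree derivation.
\end{abstract}

\section{Introduction}

Let $\hg=\g\otimes\C[t,t^{-1}]\oplus\C\kk$ be the untwisted affine Lie algebra
of a finite-dimensional complex simple Lie algebra $\g$. A $\hg$-module is
integrable if all real root vectors act on it locally nilpotently. The basic
irreducible examples are the integrable highest weight modules, the integrable
lowest weight modules, and the finite-dimensional evaluation modules
$U_{1}(z_{1})\otimes\cdots\otimes U_{r}(z_{r})$. Chari and Pressley \cite{CP2}
found that the modules
\begin{equation}\label{elist}
W\otimes U_{1}(z_{1})\otimes\cdots\otimes U_{r}(z_{r}),
\end{equation}
with $W$ an irreducible integrable highest or lowest weight module, are again
irreducible. To classify all irreducible integrable modules is an old problem
in the theory of Kac-Moody algebras; see the introduction of \cite{JL}, where
it is recorded as open.

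The classification theorems known to us all have a further finiteness
hypothesis. For the algebra $\tg=\hg\oplus\C\dd$, Chari \cite{C} and
Chari-Pressley \cite{CP1} settled the case of finite-dimensional weight spaces
(see \cite{DG} for nonintegrable modules). Dong, Li and Mason \cite{DLM}
settled the case of restricted modules. Li \cite{Li} introduced the larger
category $\CC$ of $\hg$-modules $M$ for which there is a nonzero polynomial $q$
with
\begin{equation}\label{eC}
(a\otimes t^{n}q(t))w=0\quad\mbox{for }a\in\g,\ w\in M
\mbox{ and all large $n$ (depending on $w$)}.
\end{equation}
His main theorem says that the irreducible integrable modules in $\CC$ are the
modules (\ref{elist}) with $W$ of highest weight. It was carried over to the
analogous categories for twisted affine algebras in \cite{GF}, and toroidal
versions of $\CC$ were studied in \cite{GTW}. More recently, Guo and Zhao
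\cite{GZ} classified the irreducible $\tg$-modules on which all positive root
vectors, including the imaginary ones, act locally finitely. Integrability, on
its face, says nothing about imaginary root vectors, and it gives no relation
like (\ref{eC}).

In this paper we remove the finiteness hypothesis altogether. Our main result,
Theorem \ref{tmain}, states that {\em every irreducible integrable
$\hg$-module is of the form} (\ref{elist}). Thus an irreducible integrable
module of level zero is finite-dimensional, and (\ref{eC}) holds for every
irreducible integrable module of nonnegative level. We deduce that every
irreducible integrable $\tg$-module is a highest weight module, a lowest weight
module, or the tensor product of one of these with a loop module (Theorem
\ref{tgraded}). Since a criterion for the irreducibility of such tensor
products is given in \cite{GZ}, this completes the classification for $\tg$ as
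well. Twisted affine algebras are not treated here.

The idea is to study an irreducible integrable module $M$ at a generic point
$t=x$. We extend scalars to $\C(x)$ and show, by estimating the growth of
weights, that $M\otimes\C(x)$ remains irreducible under the subalgebra of loops
whose value at $x$ lies in a Borel subalgebra of $\g$. This forces the operator
$e_{-\theta}\otimes(t-x)$, where $\theta$ is the highest root, to belong to a
locally finite action of $\sltwo$. As a result, the loops with a pole at $x$
also act on $M\otimes\C(x)$. For $w\in M$ the vector $(a\otimes(t-x)^{-1})w$ is
then a rational function of $x$, and its denominator supplies the polynomial
$q$. From here we follow Li's idea of factorizing a representation into two
commuting ones. We split off a lowest weight module and apply Li's theorem to
the remaining factor.

The sections are arranged in the following way. Section 2 recalls the results
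that we use and proves two elementary facts. Section 3 establishes
irreducibility at a generic point. Section 4 contains the classification for
$\hg$, and Section 5 the classification for $\tg$.

\section{Integrable modules for affine Lie algebras}

In this section we fix notation and state the published results on which we
rely. We then record a lemma on $\sltwo$ and use it to show that the tensor
product of a nontrivial highest weight module and a nontrivial lowest weight
module is reducible.

Fix a triangular decomposition $\g=\n_{-}\oplus\h\oplus\n_{+}$, with root
system $\Delta$ and highest root $\theta$. Normalize the invariant form by
$\<\theta,\theta\>=2$, and choose nonzero root vectors $e_{\alpha}$
($\alpha\in\Delta$) with $\<e_{\theta},e_{-\theta}\>=1$, so that
$[e_{\theta},e_{-\theta}]=\theta^{\vee}$. We write $a(n)$ for
$a\otimes t^{n}$. The bracket of $\hg$ is
$$[a(m),b(n)]=[a,b](m+n)+m\delta_{m+n,0}\<a,b\>\kk,$$
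with $\kk$ central. Let $e_{i},f_{i},h_{i}$ ($1\le i\le l$) be Chevalley
generators of $\g$, and set $e_{0}=e_{-\theta}(1)$, $f_{0}=e_{\theta}(-1)$,
$h_{0}=\kk-\theta^{\vee}$. Let $\hat{\n}_{+}$ and $\hat{\n}_{-}$ be the
subalgebras generated by $e_{0},\dots,e_{l}$ and by $f_{0},\dots,f_{l}$.
A $\hg$-module is {\em integrable} if $e_{\alpha}(n)$ is locally nilpotent on
it for all $\alpha\in\Delta$ and $n\in\Z$.

\begin{rem}\label{rfacts}
We shall use the following standard facts.

(a) (\cite{K1}, Theorems 7.4 and 9.11.) With $(a_{ij})$ the affine Cartan
matrix, $\hg$ is the Lie algebra with generators $e_{i},f_{i},h_{i}$
($0\le i\le l$) and relations
\begin{gather}
[h_{i},h_{j}]=0,\quad [h_{i},e_{j}]=a_{ij}e_{j},\quad
[h_{i},f_{j}]=-a_{ij}f_{j},\quad [e_{i},f_{j}]=\delta_{ij}h_{i},\label{echev}\\
(\ad e_{i})^{1-a_{ij}}e_{j}=(\ad f_{i})^{1-a_{ij}}f_{j}=0
\quad(i\ne j).\label{eserre}
\end{gather}

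(b) (\cite{K1}, Chapter 3; \cite{K2}.) A module is integrable as soon as all
$e_{i},f_{i}$ are locally nilpotent. An integrable module is a sum of
finite-dimensional modules for $\g$, and likewise for each subalgebra
$\C e_{i}+\C f_{i}+\C h_{i}$.

(c) (\cite{K1}, Corollary 10.4.) Let $\Lambda\in(\h\oplus\C\kk)^{*}$ be
dominant integral. The irreducible module $L^{+}(\Lambda)$ of highest weight
$\Lambda$ is generated over $\hat{\n}_{-}$ by its highest weight vector
$v^{+}$, with defining relations $f_{i}^{\Lambda(h_{i})+1}v^{+}=0$. Similarly,
the irreducible module $L^{-}(\Lambda)$ of lowest weight $-\Lambda$ is
generated over $\hat{\n}_{+}$ by a vector $v^{-}$, with defining relations
$e_{i}^{\Lambda(h_{i})+1}v^{-}=0$. These are the irreducible integrable highest
and lowest weight modules. They are trivial for $\Lambda=0$. For
$\Lambda\ne0$ they are infinite-dimensional, of positive and negative level,
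respectively.

(d) An irreducible $\hg$-module $W$ has countable dimension, so
$\End_{\hg}W=\C$ (cf. \cite{Di}). In particular $\kk$ acts as a scalar, the
level. By the density theorem, $W$ stays irreducible under any extension of the
ground field. Moreover, if $V$ is a vector space and $\hg$ acts on $W\otimes V$
through $W$, then every submodule has the form $W\otimes V'$.
\end{rem}

For a $\g$-module $U$ and $z\in\C^{\times}$, let $U(z)$ be the space $U$ with
$a(n)$ acting as $z^{n}a$ and $\kk$ as zero. By an {\em irreducible evaluation
module} we mean a module $U_{1}(z_{1})\otimes\cdots\otimes U_{r}(z_{r})$, where
$r\ge0$, the $U_{i}$ are nontrivial finite-dimensional irreducible
$\g$-modules, and the $z_{i}\in\C^{\times}$ are distinct. A module is
{\em restricted} if (\ref{eC}) holds with $q=1$. The following results are due
to Chari-Pressley, Dong-Li-Mason and Li, respectively:

\begin{thm}\label{tknown}
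{\rm (a) (\cite{CP2}, Theorem 4.2.)} If $U$ is an irreducible evaluation
module, then $L^{+}(\Lambda)\otimes U$ is irreducible.

{\rm (b) (\cite{DLM}, Theorem 3.7; \cite{Li}, Theorem 3.20.)} A restricted
integrable $\hg$-module is a direct sum of modules $L^{+}(\Lambda)$.

{\rm (c) (\cite{Li}, Theorem 3.22, Propositions 2.13 and 2.14.)} An irreducible
integrable $\hg$-module in $\CC$ is isomorphic to $L^{+}(\Lambda)\otimes U$ for
some irreducible evaluation module $U$. It determines $\Lambda$ and, up to
order and isomorphism, the pairs $(U_{i},z_{i})$.
\end{thm}

Let $\sigma$ be the automorphism $a(n)\mapsto a(-n)$, $\kk\mapsto-\kk$ of
$\hg$. Twisting by $\sigma$ exchanges the two families $L^{\pm}(\Lambda)$ and
preserves the family of irreducible evaluation modules. So each part of Theorem
\ref{tknown} has a lowest weight version.

The next lemma is well known, and we shall use it several times.

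\begin{lem}\label{lsl2}
Let $V_{1},V_{2}$ be locally finite modules for $\sltwo$, with standard basis
$e,f,h$, over a field of characteristic zero. Let $\phi:V_{1}\to V_{2}$ be a
linear map with $[e,\phi]=0$ and $[h,\phi]=n\phi$, where $n\in\Z$. If $n<0$,
then $\phi=0$. If $n\ge0$, then $(\ad f)^{n+1}\phi=0$. In particular, a linear
map which commutes with $e$ and $h$ commutes with $f$.
\end{lem}

\begin{proof}
Given a finite-dimensional submodule $V_{1}'\subset V_{1}$, choose a
finite-dimensional submodule $V_{2}'\supset\phi(V_{1}')$. In the
finite-dimensional module $\Hom(V_{1}',V_{2}')$, the restriction of $\phi$ has
weight $n$ and is killed by $e$. Hence the assertions hold on $V_{1}'$.
\end{proof}

The first half of the following proof is the classical form of Lusztig's
presentation of such tensor products (\cite{Lu}, Section 23.3).

\begin{prop}\label{preducible}
If $\Lambda$ and $\Lambda'$ are nonzero, the $\hg$-module
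$L^{+}(\Lambda)\otimes L^{-}(\Lambda')$ is reducible.
\end{prop}

\begin{proof}
Set $\mu=\Lambda-\Lambda'$. Suppose that $X$ is an integrable module with a
nonzero vector $y$ of weight $\mu$ such that, for each $i$, either $e_{i}y=0$
or $f_{i}y=0$. In the second case $\mu(h_{i})\le0$ and
$e_{i}^{1-\mu(h_{i})}y=0$. So $e_{i}^{\Lambda'(h_{i})+1}y=0$ in both cases. By
Remark \ref{rfacts}(c) there is an $\hat{\n}_{+}$-homomorphism
$\phi:L^{-}(\Lambda')\to X$ with $\phi(v^{-})=y$. In the $\hg$-module
$\Hom(L^{-}(\Lambda'),X)$, the vector $\phi$ is a highest weight vector of
weight $\Lambda$, and Lemma \ref{lsl2} shows that it is killed by each
$f_{i}^{\Lambda(h_{i})+1}$. It therefore generates $L^{+}(\Lambda)$, and we
obtain a nonzero homomorphism $L^{+}(\Lambda)\otimes L^{-}(\Lambda')\to X$.

Such a pair $(X,y)$ exists. If $\pm\mu(\kk)>0$, then $\pm\mu$ is conjugate
under the affine Weyl group to a dominant integral weight $\Lambda''$, and we
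take an extremal vector of weight $\mu$ in $X=L^{\pm}(\Lambda'')$. If
$\mu(\kk)=0$, we take an extremal vector of weight $\mu$ in $X=U(1)$, where $U$
is the finite-dimensional irreducible $\g$-module with extremal weight
$\mu|_{\h}$. In each case $X$ is locally finite over $\hat{\n}_{+}$ or over
$\hat{\n}_{-}$. But $v^{+}\otimes v^{-}$ generates
$v^{+}\otimes L^{-}(\Lambda')$ over $\hat{\n}_{+}$ and
$L^{+}(\Lambda)\otimes v^{-}$ over $\hat{\n}_{-}$, and both spaces are
infinite-dimensional. So our nonzero homomorphism is not injective.
\end{proof}

\section{Irreducibility at a generic point}

In this section and the next, {\em $M$ is an irreducible integrable
$\hg$-module, of level $\ell$}. Here we show that $M$ remains irreducible under
a certain subalgebra attached to a generic point. From now on, weights are
taken with respect to $\h$, and $\CU(\cdot)$ denotes the universal enveloping
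algebra.

Let $x$ be a formal variable and $\K=\C(x)$. For a complex vector space $V$ set
$V_{\K}=V\otimes\K$. By Remark \ref{rfacts}(d), $M_{\K}$ is an irreducible
module for the $\K$-Lie algebra $\hg_{\K}$. Set
\begin{equation}
\fa=\big(\g\otimes(t-x)\K[t,t^{-1}]\big)\oplus\K\kk,\qquad
\fb=(\h\oplus\n_{+})_{\K}\oplus\fa .
\end{equation}
Then $\fa$ is an ideal, $\fb$ is a subalgebra, and
$\hg_{\K}=\g_{\K}\oplus\fa=(\n_{-})_{\K}\oplus\fb$. Modules for these algebras,
and their homomorphisms and tensor products, are taken over $\K$.

We begin with an estimate for weights. Let $h\in\h$ be an element of the coroot
lattice with $\alpha(h)\ne0$ for all $\alpha\in\Delta$, and set
$\kappa=\max_{\alpha}\alpha(h)$. A {\em monomial} is a product
$a_{1}(n_{1})\cdots a_{r}(n_{r})$, with $r\ge0$, in which each $a_{i}$ is one of
the $e_{\alpha}$ or lies in $\h$. Its {\em length} is $r$ and its {\em degree}
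is $|n_{1}|+\cdots+|n_{r}|$. A factor $e_{\alpha}(n)$ with $\alpha(h)>0$ is
called {\em raising}, and so is a monomial with only such factors. Let
$\CF_{d}\subset\End M$ be the span of the monomials of degree at most $d$. For
a nonzero finite-dimensional $\h$-stable subspace $P\subset M$, let
$\tau_{P}(d)$ be the supremum of the (integral) eigenvalues of $h$ on
$\CF_{d}P$.

\begin{lem}\label{lgrowth}
For each integer $N\ge1$ there is a constant $C_{N}$ such that
$$\tau_{P}(d)\le C_{N}+\kappa d/N\quad\mbox{for all }d\ge0.$$
Moreover, $\tau_{P}(d)$ is the eigenvalue of $h$ on a nonzero vector $uy$,
where $u$ is a raising monomial of degree at most $d$ and $y\in P$ is a weight
vector.
\end{lem}

\begin{proof}
Interchanging two adjacent factors changes a monomial by a combination of
shorter monomials of no larger degree. Fix a total order on the finitely many
raising factors $e_{\alpha}(n)$ with $|n|\le N$. Then $\CF_{d}P$ is spanned by
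vectors $u_{1}u_{2}u_{3}y$, where $y\in P$ is a weight vector, $u_{3}$ is an
ordered product of these factors, $u_{2}$ is a product of raising factors with
$|n|>N$, $u_{1}$ has no raising factor, and the total degree is at most $d$.
By local nilpotence, all the vectors $u_{3}y$ lie in a finite-dimensional space
which does not depend on $d$. The monomial $u_{2}$ has at most $d/N$ factors,
and $u_{1}$ does not increase the eigenvalue of $h$. This gives the bound. For
the last assertion, choose a nonzero $u_{1}u_{2}u_{3}y$ with eigenvalue
$\tau_{P}(d)$ and take $u=u_{2}u_{3}$.
\end{proof}

Write $M[x]=M\otimes\C[x]\subset M_{\K}$. For a finite set $B$ of weight
vectors in $M[x]$, let $P(B)\subset M$ be the span of all the coefficients of
the members of $B$. This space is finite-dimensional and $\h$-stable.

\begin{lem}\label{lcoefficients}
Every nonzero $\h$-stable $\fa$-submodule $X$ of $M_{\K}$ contains a finite set
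$B$ of weight vectors in $M[x]$ such that $P(B)$ is nonzero and is stable under
all $e_{\alpha}(0)$ with $\alpha(h)>0$.
\end{lem}

\begin{proof}
Let $B\subset X\cap M[x]$ be a finite set of weight vectors, and let
$\alpha\in\Delta$, $n\in\Z$. Choose $N\ge1$ larger than the degrees in $x$ of
the members of $B$. The element $e_{\alpha}(n+N)-x^{N}e_{\alpha}(n)$ lies in
$\fa$, and it is locally nilpotent because its two terms commute. So the
vectors
$$\big(e_{\alpha}(n+N)-x^{N}e_{\alpha}(n)\big)^{j}w
=\sum_{i=0}^{j}\binom{j}{i}(-1)^{i}x^{Ni}\,
e_{\alpha}(n+N)^{j-i}e_{\alpha}(n)^{i}w,$$
for $j\ge0$ and $w\in B$, form a finite set $B'$ of weight vectors in
$X\cap M[x]$. Terms with different $i$ involve disjoint sets of powers of $x$.
Hence
\begin{equation}\label{estep}
P(B')=\C[e_{\alpha}(n),e_{\alpha}(n+N)]\,P(B).
\end{equation}

List the roots with $\alpha(h)>0$ as $\beta_{1},\dots,\beta_{p}$, in such a way
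that $\beta_{j}(h)$ is nondecreasing. Let $B_{0}$ consist of one nonzero weight
vector in $X\cap M[x]$. We define sets $B_{j}$ and finite sets $A_{j}\subset\Z$
recursively. Let $A_{j}'$ be the union of $\{0\}$ and the sets $A_{i}+A_{i'}$
with $1\le i,i'<j$. Starting from $B_{j-1}$, apply the above construction with
$\alpha=\beta_{j}$, successively for each $n\in A_{j}'$. By (\ref{estep}), the
resulting set $B_{j}$ satisfies
$$P(B_{j})=\C[\,e_{\beta_{j}}(n)\mid n\in A_{j}\,]\,P(B_{j-1})$$
for some finite set $A_{j}\supset A_{j}'$.

If $\beta_{i}+\beta_{i'}=\beta_{j}$, then $i,i'<j$. So the elements
$e_{\beta_{j}}(n)$ with $1\le j\le p$ and $n\in A_{j}$ span a Lie subalgebra
$\mathfrak{m}$, which contains every $e_{\beta_{j}}(0)$. By the PBW theorem,
$P(B_{p})=\CU(\mathfrak{m})P(B_{0})$. Thus $B=B_{p}$ has the required
properties.
\end{proof}

\begin{de}
A {\em graded $\fa$-module} is a module $X$ for $\h_{\K}\oplus\fa$ which is the
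direct sum of weight spaces $X_{\mu}$, with $\mu$ in the weight lattice of
$\g$. We denote by $S(X)$ the set of weights $\chi$ for which there exist a
graded submodule $X'\subset X$ and a nonzero $\fa$-homomorphism
$\phi:X'\to M_{\K}$ with $\phi(X'_{\mu+\chi})\subset(M_{\K})_{\mu}$ for all
$\mu$.
\end{de}

Adding a fixed weight $\lambda$ to all the weights of $X$ replaces $S(X)$ by
$S(X)+\lambda$. We also have:

\begin{lem}\label{lS}
{\rm (a)} If $Y$ is a graded submodule of $X$, then $S(X)=S(Y)\cup S(X/Y)$.

{\rm (b)} If $X$ is a sum of graded submodules $X_{i}$, then
$S(X)=\bigcup_{i}S(X_{i})$.

{\rm (c)} Suppose that the graded $\fa$-module $X$ is a $\hg_{\K}$-module,
generated by a $\fb$-submodule $Y$. Then every element of $S(X/Y)$ has the form
$\chi-\gamma$, where $\chi\in S(Y)$ and $\gamma$ is a nonempty sum of positive
roots.
\end{lem}

\begin{proof}
In (a) the inclusion $\supset$ is clear. Conversely, a nonzero map $\phi$ on
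$X'$ either is nonzero on $X'\cap Y$ or descends to $(X'+Y)/Y$. For finite
sums, (b) follows from (a). The general case follows because a nonzero $\phi$
is nonzero on the intersection of $X'$ with some finite sum.

For (c), let $Y_{j}$ be the sum of the spaces
$e_{-\gamma_{1}}\cdots e_{-\gamma_{i}}Y$, where $0\le i\le j$ and
$\gamma_{1},\dots,\gamma_{i}$ are positive roots. By the PBW theorem,
$X=\bigcup_{j}Y_{j}$. Since $\fa$ is an ideal, each $Y_{j}$ is a graded
$\fa$-submodule, and for $j\ge1$ the operator
$e_{-\gamma_{1}}\cdots e_{-\gamma_{j}}$ induces an $\fa$-homomorphism
$Y\to Y_{j}/Y_{j-1}$. It lowers weights by $\gamma_{1}+\cdots+\gamma_{j}$, and
the images of these homomorphisms span $Y_{j}/Y_{j-1}$. Now apply (a) and (b).
\end{proof}

The following is the key step:

\begin{prop}\label{pnoshift}
We have $S(M_{\K})=\{0\}$.
\end{prop}

\begin{proof}
The identity map shows that $0\in S(M_{\K})$. Suppose that
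$0\ne\chi\in S(M_{\K})$, with corresponding map $\phi:X'\to M_{\K}$. Choose the
element $h$ above so that $\chi(h)\ge1$. Apply Lemma \ref{lcoefficients} to
$\phi(X')$, and set $P=P(B)$. For each $w\in B$ choose a weight vector
$\tilde{w}\in X'$ with $\phi(\tilde{w})=w$. As $M$ is irreducible, we have
$M=\bigcup_{d}\CF_{d}P$. So there is an integer $C\ge1$ such that all the
vectors $\tilde{w}$ lie in $(\CF_{C}P)_{\K}$. We claim that
\begin{equation}\label{elinear}
\tau_{P}(d+C)\ge\tau_{P}(d)+1\quad\mbox{for all }d\ge0.
\end{equation}
This gives $\tau_{P}(jC)\ge\tau_{P}(0)+j$ for all $j\ge 0$, which contradicts
Lemma \ref{lgrowth} when $N>\kappa C$.

To prove the claim, fix $d$ and set $m=\tau_{P}(d)$. Consider the pairs
$(u,y)$ in which $u$ is a raising monomial, $y\in P$ is a weight vector, and
$uy$ is nonzero with $h$-eigenvalue $m$. Choose a pair with $u$ of least
degree, and among those with $u$ of least length. By Lemma \ref{lgrowth}, such
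a pair exists and $u$ has degree at most $d$. Write
$u=e_{\alpha_{1}}(n_{1})\cdots e_{\alpha_{r}}(n_{r})$, with
$\alpha_{1},\dots,\alpha_{r}\in\Delta$, and let $\mu$ be the weight of $y$.

No $n_{i}$ is zero. Indeed, if $u=u'e_{\alpha}(0)u''$, then
$$uy=u'u''(e_{\alpha}(0)y)+u'[e_{\alpha}(0),u'']y .$$
Since $e_{\alpha}(0)y\in P$, the right side is a combination of vectors
$u_{1}y_{1}$ with $h$-eigenvalue $m$, where $y_{1}\in P$ is a weight vector and
$u_{1}$ is a raising monomial of the same degree as $u$ and of smaller length.
All of these vanish by the choice of $u$, whereas $uy\ne0$.

Now set
$$\hat{u}=\big(e_{\alpha_{1}}(n_{1})-x^{n_{1}}e_{\alpha_{1}}(0)\big)\cdots
\big(e_{\alpha_{r}}(n_{r})-x^{n_{r}}e_{\alpha_{r}}(0)\big)\in\CU(\fa).$$
Then $\hat{u}-u$ is a $\K$-linear combination of raising monomials which have
the same weight as $u$ and smaller degree. By the choice of $u$, they kill the
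weight space $P_{\mu}$. This space is spanned by the coefficients of the
members of $B$ of weight $\mu$, and $uP_{\mu}\ne0$. So there is a $w\in B$ of
weight $\mu$ with $\hat{u}w=uw\ne0$. Since $\phi(\hat{u}\tilde{w})=\hat{u}w$,
the vector $\hat{u}\tilde{w}$ is nonzero. It lies in $(\CF_{d+C}P)_{\K}$ and
has $h$-eigenvalue $m+\chi(h)$. This proves (\ref{elinear}).
\end{proof}

We regard any $\g_{\K}$-module as a $\hg_{\K}$-module on which $\fa$ acts as
zero, that is, as an evaluation module at the point $x$.

\begin{prop}\label{ptensor}
For every finite-dimensional irreducible $\g_{\K}$-module $V$, the
$\hg_{\K}$-module $V\otimes M_{\K}$ is irreducible.
\end{prop}

\begin{proof}
Let $v_{\lambda}\in V$ be a highest weight vector, of weight $\lambda$, and let
$D$ be a nonzero submodule of $V\otimes M_{\K}$. The functionals $\xi\in V^{*}$
with $(\xi\otimes1)D=0$ form a proper $\g_{\K}$-submodule of $V^{*}$, which
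must be zero. Taking $\xi\ne0$ of weight $-\lambda$, we see that
$\lambda\in S(D)$. On the other hand, by Proposition \ref{pnoshift} and Lemma
\ref{lS}(b), $S((V/\K v_{\lambda})\otimes M_{\K})$ consists of the weights of
$V$ other than $\lambda$. So $D$ does not embed in this graded $\fa$-module.
Hence
$$D\cap(v_{\lambda}\otimes M_{\K})=v_{\lambda}\otimes N$$
for some nonzero $\fb$-submodule $N$ of $M_{\K}$.

Since $N$ generates $M_{\K}$ and $S(N)\subset\{0\}$, Lemma \ref{lS}(c) shows
that $0\notin S(M_{\K}/N)$. But $S(M_{\K}/N)\subset S(M_{\K})=\{0\}$. Thus
$S(M_{\K}/N)$ is empty.

Set $T=(V\otimes M_{\K})/D$. This module is generated by the image $Y$ of
$v_{\lambda}\otimes M_{\K}$, which is a $\fb$-submodule. As a graded
$\fa$-module, $Y$ is $M_{\K}/N$ with its weights shifted by $\lambda$. So
$S(Y)$ is empty, and by Lemma \ref{lS}(a),(c) so is $S(T)$. As a graded
$\fa$-module, $\Hom_{\K}(V,T)$ is a finite direct sum of shifts of $T$, so that
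$S(\Hom_{\K}(V,T))$ is empty too. Consequently the $\hg_{\K}$-homomorphism
$$M_{\K}\to\Hom_{\K}(V,T),\qquad w\mapsto(v\mapsto v\otimes w+D)$$
is not injective. Since $M_{\K}$ is irreducible, it is zero, and therefore
$T=0$.
\end{proof}

\begin{thm}\label{tgeneric}
$M_{\K}$ is an irreducible $\fb$-module.
\end{thm}

\begin{proof}
A nonzero $\fb$-submodule contains a highest weight vector $v$ for $\g_{\K}$,
and $V=\CU(\g_{\K})v$ is a finite-dimensional irreducible $\g_{\K}$-module. By
Proposition \ref{ptensor}, $V^{*}\otimes M_{\K}=\Hom_{\K}(V,M_{\K})$ is an
irreducible $\hg_{\K}$-module, on which $\fa$ acts through $M_{\K}$. The
inclusion $\iota:V\to M_{\K}$ is a nonzero element killed by $\g_{\K}$. Hence
$\CU(\fa)\iota=\CU(\hg_{\K})\iota=\Hom_{\K}(V,M_{\K})$. Evaluating at $v$, we
get $\CU(\fa)v=M_{\K}$.
\end{proof}

\section{Classification of irreducible integrable $\hg$-modules}

In this section we first extend the action on $M_{\K}$ to loops with a pole at
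$t=x$. We then use this extension to factorize $M$ and to prove the main
theorem.

Set $s=t-x$ and
$$E=e_{-\theta}\otimes s=e_{-\theta}(1)-xe_{-\theta}(0).$$
This operator is locally nilpotent on $M_{\K}$. For a nonzero $w\in M_{\K}$
with $\theta^{\vee}w=\nu w$, let $\varepsilon(w)$ be the largest $j$ with
$E^{j}w\ne0$. We have $\varepsilon(w)\ge\nu$. To see this, we may assume that
$\nu>0$ and that $w\in M[x]$, with leading coefficient $w'$. Then $E^{\nu}w$
has the coefficient $(-e_{-\theta}(0))^{\nu}w'$, which is nonzero by
$\sltwo$-theory. We may therefore define
\begin{equation}\label{elevels}
\ell_{-}=\min\{\varepsilon(w)-\nu\mid \nu\in\Z,\ 0\ne w\in M_{\K},\
\theta^{\vee}w=\nu w\},\qquad \ell_{+}=\ell+\ell_{-}.
\end{equation}

For rational functions $\varphi,\psi$ of $t$, set
$$\omega(\varphi,\psi)=\ell_{+}\Res_{t=0}\psi\,d\varphi
+\ell_{-}\Res_{t=\infty}\psi\,d\varphi .$$
For a $\K$-subalgebra $R$ of $\K(t)$, let $\CL(R)=\g\otimes R\oplus\K\one$ be
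the Lie algebra with $\one$ central and
\begin{equation}\label{ebracket}
[a\otimes\varphi,b\otimes\psi]
=[a,b]\otimes\varphi\psi+\<a,b\>\omega(\varphi,\psi)\one .
\end{equation}
In all its representations $\one$ is to act as the identity. Set
$$\CL=\CL(\K[t^{\pm1},s^{-1}]),\qquad \CL_{t}=\CL(\K[t^{\pm1}]),\qquad
\CL_{s}=\CL(\K[s^{\pm1}]).$$
By partial fractions, $\CL=\CL_{t}+\CL_{s}$ and
$\CL_{t}\cap\CL_{s}=\CL(\K[t])$. We have
\begin{equation}\label{eomega}
\omega(t^{m},t^{n})=\ell m\delta_{m+n,0},\qquad
\omega(s^{m},s^{n})=-\ell_{-}m\delta_{m+n,0}.
\end{equation}
By the first formula, $M_{\K}$ is an $\CL_{t}$-module. The elements
$$E,\qquad F=e_{\theta}\otimes s^{-1},\qquad
H=[E,F]=-\theta^{\vee}-\ell_{-}\one$$
form a standard basis of a subalgebra $\fs\cong\sltwo(\K)$ of $\CL$. The
adjoint action of $\fs$ on $\CL$ is locally finite, since $\ad E$ and $\ad F$
are nilpotent and $\ad H$ is diagonalizable. So far $E$ and $H$ act on
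$M_{\K}$, but $F$ does not.

Let $\h'\subset\h$ be the kernel of $\theta$, let $\g'$ be the span of $\h$ and
the $e_{\alpha}$ with $\alpha\ne-\theta$, and set
$$\fu=(\h'\oplus\n_{+})_{\K}\oplus(\g'\otimes\K s)\oplus
(\g\otimes s^{2}\K[t^{\pm1}])\oplus\K\one\subset\CL_{t}.$$
This is an $\fs$-submodule of $\CL$, because
$$[e_{\theta},\h'+\n_{+}]=0,\quad [e_{\theta},\g']\subset\n_{+},\quad
[e_{\theta},\g]\subset\g',\quad [e_{-\theta},\h'+\n_{+}]\subset\g'.$$
A $\K$-subspace of $M_{\K}$ which is stable under $\fu$, $E$ and $H$ is a
$\fb$-submodule.

The next proposition says that $E$ is a Lefschetz operator on $M_{\K}$. Its
proof ends with the usual primitive decomposition (cf. \cite{LoL}).

\begin{prop}\label{plefschetz}
The action of $E$ and $H$ on $M_{\K}$ extends to a locally finite action of
$\fs$.
\end{prop}

\begin{proof}
For $n\in\Z$, let $M^{(n)}\subset M_{\K}$ be the eigenspace of $H$ with
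eigenvalue $n$. For $m\ge0$ set $Z_{m}=\{w\in M^{(-m)}\mid E^{m+1}w=0\}$. If
$\theta^{\vee}w=\nu w$, then $w\in M^{(-\nu-\ell_{-})}$. So (\ref{elevels})
implies that
\begin{equation}\label{einjective}
E^{m}\mbox{ is injective on }M^{(-m)}\mbox{ for all }m\ge0 .
\end{equation}
Also, a vector $w$ which attains the minimum in (\ref{elevels}) lies in
$Z_{\varepsilon(w)}$. Hence
\begin{equation}\label{eN}
N=\sum_{m\ge0}\sum_{j=0}^{m}E^{j}Z_{m}
\end{equation}
is nonzero.

A locally finite $\fs$-module is a direct sum of finite-dimensional irreducible
ones. It follows that $N$ is the sum of the images of all linear maps
$\phi:V\to M_{\K}$ which commute with $E$ and $H$, where $V$ runs through the
locally finite $\fs$-modules. If $\phi$ is such a map, then so is
$$\fu\otimes V\to M_{\K},\qquad u\otimes v\mapsto u\phi(v).$$
Thus $N$ is stable under $\fu$, as well as under $E$ and $H$. By Theorem
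\ref{tgeneric}, $N=M_{\K}$.

By (\ref{einjective}), $E^{j}$ is injective on $Z_{m}$ for $j\le m$. Moreover
the sum (\ref{eN}) is direct. Indeed, consider a relation
$\sum_{j}E^{j}w_{j}=0$ in $M^{(n)}$, where $j\ge\max(0,n)$ and
$w_{j}\in Z_{2j-n}$. Suppose that $J$ is the largest index with $w_{J}\ne0$.
Applying $E^{J-n}$ kills the terms with $j<J$ and gives $E^{2J-n}w_{J}=0$,
contrary to (\ref{einjective}). So $M_{\K}$ is a direct sum of subspaces with
bases $w,Ew,\dots,E^{m}w$, where $w$ runs through a basis of $Z_{m}$. On each
of them we let $F$ act as in the irreducible $\fs$-module of dimension $m+1$.
\end{proof}

\begin{thm}\label{textension}
The action of $\CL_{t}$ on $M_{\K}$ extends to a representation $\rho$ of
$\CL$, in which $e_{\alpha}\otimes\varphi$ is locally nilpotent for all
$\alpha\in\Delta$ and $\varphi\in\K[t^{\pm1},s^{-1}]$.
\end{thm}

\begin{proof}
Let $\tilde{F}$ be the operator by which $F$ acts in Proposition
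\ref{plefschetz}. The action map $\fu\otimes M_{\K}\to M_{\K}$ commutes with
$E$ and $H$, so by Lemma \ref{lsl2} it is an $\fs$-homomorphism. In particular,
$\tilde{F}$ commutes with $\h'+\n_{+}$.

Assign to $e_{0},f_{0},h_{0}$ the operators $E,\tilde{F},H$, and let
$e_{i},f_{i},h_{i}\in\g$ act as before for $i\ge1$. Those of the relations
(\ref{echev}) which do not involve $f_{0}$ hold already in $\CL_{t}$. Those
which involve $f_{0}$ follow from the relations of $\fs$ and the preceding
paragraph, since $\h=\h'\oplus\C\theta^{\vee}$. Each of the $l+1$ copies of
$\sltwo$ acts locally finitely, so the relations (\ref{eserre}) follow from
Lemma \ref{lsl2}, applied to the triples $(e_{i},f_{i},h_{i})$ and
$(f_{i},e_{i},-h_{i})$. By Remark \ref{rfacts}(a),(b), we obtain a second
integrable representation of $\hg$ on $M_{\K}$, by $\K$-linear operators. In it
$\kk=h_{0}+\theta^{\vee}$ acts as $-\ell_{-}$. Writing $s$ for its loop
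variable and using (\ref{eomega}), we regard it as a representation of
$\CL_{s}$.

The representations of $\CL_{t}$ and $\CL_{s}$ agree on $\CL(\K[t])$, because
this algebra is generated by $\g$, $E$ and $\one$. So together they define a
linear map $\rho:\CL\to\End_{\K}M_{\K}$. Consider the subalgebra
$$\CL'=\{X\in\CL\mid[\rho(X),\rho(Y)]=\rho([X,Y])\mbox{ for all }Y\in\CL\}.$$
It contains $\CL_{t}\cap\CL_{s}$, and in particular $E$ and $H$. By Lemma
\ref{lsl2}, applied to the map $\CL\otimes M_{\K}\to M_{\K}$ given by $\rho$,
it also contains $F$. Hence it contains $\CL_{s}$. For $X\in\CL_{t}$, the
defining identity now holds both for $Y\in\CL_{t}$ and for $Y\in\CL_{s}$. Thus
$\CL'=\CL$, and $\rho$ is a representation.

Finally, $e_{\alpha}\otimes\varphi$ is a linear combination of elements
$e_{\alpha}\otimes t^{n}$ and $e_{\alpha}\otimes s^{n}$, which commute and act
locally nilpotently.
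\end{proof}

For example, on $L^{+}(\Lambda)\otimes U(z)$ the element $a\otimes s^{-1}$ acts
as
$$-\sum_{n\ge0}x^{-n-1}a(n)\otimes1+(z-x)^{-1}(1\otimes a),$$
so the evaluation point appears as a pole in $x$. This suggests the following:

\begin{lem}\label{lrational}
For each $w\in M$ there is a monic polynomial $q\in\C[t]$ such that
$\rho(\g\otimes q(t)s^{-n})w=0$ for all large $n$.
\end{lem}

\begin{proof}
Let $\partial=\partial/\partial x$. It acts on $M_{\K}$, and it acts on $\CL$
with $\partial t=0$ and $\partial\one=0$. The latter action is a $\C$-linear
derivation, since $\partial$ commutes with Laurent expansion at $t=0$ and
$t=\infty$. For $X\in\CL$ set
$$D(X)=[\partial,\rho(X)]-\rho(\partial X).$$
Then $D$ is a $\K$-linear map from $\CL$ to $\End_{\K}M_{\K}$ which vanishes on
$\CL_{t}$ and satisfies $D([X,Y])=[D(X),\rho(Y)]+[\rho(X),D(Y)]$. Hence
$[\rho(E),D(F)]=0$ and $[\rho(H),D(F)]=-2D(F)$. By Lemma \ref{lsl2}, $D(F)=0$.
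Since $\CL_{t}$ and $F$ generate $\CL$, we get $D=0$. As $\partial w=0$, it
follows that
\begin{equation}\label{ederivative}
\rho(a\otimes\partial^{n}\varphi)w
=\partial^{n}\big(\rho(a\otimes\varphi)w\big)
\end{equation}
for $a\in\g$, $\varphi\in\K[t^{\pm1},s^{-1}]$ and $n\ge0$.

Because $\g$ is finite-dimensional, there is a monic polynomial $q$ such that
$\rho(a\otimes q(x)s^{-1})w\in M[x]$ for all $a\in\g$. Take
$\varphi=q(x)s^{-1}$ in (\ref{ederivative}). The right side vanishes for large
$n$. On the left side, $(q(t)-q(x))s^{-1}$ is a polynomial in $t$ and $x$, so
that $\partial^{n}\varphi=n!\,q(t)s^{-n-1}$ for large $n$.
\end{proof}

The following factorization is modelled on the one obtained by Li for the
category $\CC$ (\cite{Li}, Theorem 3.10).

\begin{thm}\label{tfactor}
Let $\pi$ be the representation of $\hg$ on $M$. There are two commuting
integrable representations $\pi_{+}$ and $\pi_{-}$ of $\hg$ on $M$ such that
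$\pi=\pi_{+}+\pi_{-}$, the module $(M,\pi_{+})$ lies in $\CC$, and the module
$(M,\pi_{-}\circ\sigma)$ is restricted.
\end{thm}

\begin{proof}
Fix a nonzero $w\in M$, and let $q$ be as in Lemma \ref{lrational}.

{\bf Step 1:} {\em We specialize $x$ to a complex number.} Since $M$ has
countable dimension, the vectors $\rho(a\otimes s^{-n})v\in M\otimes\C(x)$, for
$a\in\g$, $n\ge1$, $v\in M$, have only countably many poles altogether. Choose
$c\in\C^{\times}$ which is not one of them, and let $\CO\subset\K$ be the ring
of rational functions regular at $c$. As $x$ is a unit of $\CO$, the ring
$\CO[t^{\pm1},s^{-1}]$ has the $\CO$-basis consisting of $t^{m}$ ($m\in\Z$) and
$s^{-n}$ ($n\ge1$). The Laurent expansions of its elements at $t=0$ and
$t=\infty$ have coefficients in $\CO$. Therefore
$\g\otimes\CO[t^{\pm1},s^{-1}]\oplus\CO\one$ is an $\CO$-subalgebra of $\CL$
which preserves $M\otimes\CO$. Reducing modulo $x-c$, we get a representation
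$\rho_{c}$ on $M$ of the complex Lie algebra
$$\g\otimes R\oplus\C\one,\qquad R=\C[t^{\pm1},(t-c)^{-1}],$$
with bracket (\ref{ebracket}). We have $\rho_{c}(a\otimes t^{m})=\pi(a(m))$,
every $\rho_{c}(e_{\alpha}\otimes\varphi)$ is locally nilpotent, and for some
$n_{0}\ge1$,
\begin{equation}\label{ekill}
\rho_{c}\big(\g\otimes q(t)(t-c)^{-n}\big)w=0\quad\mbox{for }n\ge n_{0}.
\end{equation}

Let $J_{n}$ be the space of those $\varphi\in qR$ which vanish to order at
least $n$ at both $0$ and $\infty$.

{\bf Step 2:} {\em Every $v\in M$ is killed by $\rho_{c}(\g\otimes J_{n})$ for
large $n$.} If $n$ is large and $\varphi\in J_{n}$, then $\varphi/q$ has no
pole other than $c$ and vanishes to order at least $n_{0}$ at $\infty$. So it
is a combination of the $(t-c)^{-j}$ with $j\ge n_{0}$. By (\ref{ekill}), the
assertion holds for $v=w$. For $m\in\Z$ and $n>|m|$, we have
$t^{m}J_{n}\subset J_{n-|m|}$ and $\omega(J_{n},t^{m})=0$. Hence the vectors
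for which the assertion holds form a $\hg$-submodule, which must be $M$.

{\bf Step 3:} {\em We split off the point $\infty$.} The function
$\eta=t\,q(t)(t-c)^{-1-\deg q}$ lies in $qR$ and satisfies $\eta(0)=0$,
$\eta(\infty)=1$. For $n\ge1$ set
$$\epsilon_{n}=1-(1-\eta^{n})^{n}\in qR .$$
Then $\epsilon_{n}$ vanishes to order at least $n$ at $0$, and $1-\epsilon_{n}$
vanishes to order at least $n$ at $\infty$. So $\epsilon_{n+1}-\epsilon_{n}$
and $\epsilon_{n}^{2}-\epsilon_{n}$ lie in $J_{n}$. By Step 2, for fixed
$a\in\g$, $m\in\Z$ and $v\in M$, the vector
$\rho_{c}(a\otimes\epsilon_{n}t^{m})v$ does not depend on $n$ once $n$ is
large. Define $\pi_{-}(a(m))v$ to be this vector, and set
$\pi_{-}(\kk)=-\ell_{-}$ and $\pi_{+}=\pi-\pi_{-}$.

For fixed $m,m'$ and large $n$, we have
$$\omega(t^{m},\epsilon_{n}t^{m'})
=\omega(\epsilon_{n}t^{m},\epsilon_{n}t^{m'})=-\ell_{-}m\delta_{m+m',0}.$$
Apply (\ref{ebracket}) to these two pairs of functions and let both sides act
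on a given vector, with $n$ large. Since
$\epsilon_{n}^{2}-\epsilon_{n}\in J_{n}$, we obtain
$$[\pi(X),\pi_{-}(Y)]=[\pi_{-}(X),\pi_{-}(Y)]=\pi_{-}([X,Y])
\quad\mbox{for }X,Y\in\hg .$$
Thus $\pi_{-}$ is a representation, it commutes with $\pi_{+}$, and $\pi_{+}$
is a representation too.

The operators $\rho_{c}(e_{\alpha}\otimes\varphi)$, for fixed $\alpha$, commute
with one another, and hence with $\pi_{\pm}(e_{\alpha}(m))$. For given $v$, we
have $\pi_{\pm}(e_{\alpha}(m))v=\rho_{c}(e_{\alpha}\otimes\varphi_{\pm})v$ with
suitable $\varphi_{\pm}\in R$. It follows that
$\pi_{\pm}(e_{\alpha}(m))^{j}v=\rho_{c}(e_{\alpha}\otimes\varphi_{\pm})^{j}v$,
which is zero for large $j$. So both representations are integrable.

Finally, suppose that $\g\otimes J_{N}$ kills $v$, and let $m\ge N$. For large
$n$, both $\epsilon_{n}t^{-m}$ and $(1-\epsilon_{n})t^{m}q(t)$ lie in $J_{N}$.
Hence $\pi_{-}(a(-m))v=0$ and $\pi_{+}(a\otimes t^{m}q(t))v=0$ for all
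$a\in\g$. These are the two remaining assertions.
\end{proof}

We have now reached the main result of the paper:

\begin{thm}\label{tmain}
Up to isomorphism, the irreducible integrable $\hg$-modules are exactly the
modules
$$L^{\pm}(\Lambda)\otimes U_{1}(z_{1})\otimes\cdots\otimes U_{r}(z_{r}),$$
where $\Lambda$ is dominant integral, $r\ge0$, $U_{1},\dots,U_{r}$ are
nontrivial finite-dimensional irreducible $\g$-modules, and $z_{1},\dots,z_{r}$
are distinct nonzero complex numbers. Such a module determines $\Lambda$, the
sign if $\Lambda\ne0$, and, up to order and isomorphism, the pairs
$(U_{i},z_{i})$.
\end{thm}

\begin{proof}
The listed modules are integrable, and they are irreducible by Theorem
\ref{tknown}(a) and its twist by $\sigma$. The sign is that of the level, and
the rest of the uniqueness assertion follows from Theorem \ref{tknown}(c).

Conversely, let $M$ be irreducible and integrable, with $\pi_{\pm}$ as in
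Theorem \ref{tfactor}. By Theorem \ref{tknown}(b), $(M,\pi_{-})$ contains a
module $W=L^{-}(\Lambda')$. Let $M'$ be the space of $\hg$-homomorphisms from
$W$ to $(M,\pi_{-})$, with $\hg$ acting through $\pi_{+}$. Since
$\pi=\pi_{+}+\pi_{-}$, the evaluation map $W\otimes M'\to(M,\pi)$ is a
$\hg$-homomorphism. It is injective by Remark \ref{rfacts}(d), and surjective
because $M$ is irreducible. In particular, $M'$ is irreducible. Evaluation at a
nonzero vector of $W$ embeds $M'$ in $(M,\pi_{+})$, so $M'$ is integrable and
lies in $\CC$. By Theorem \ref{tknown}(c),
$$M\cong L^{-}(\Lambda')\otimes L^{+}(\Lambda)\otimes U$$
for some $\Lambda$ and some irreducible evaluation module $U$. Then
$L^{-}(\Lambda')\otimes L^{+}(\Lambda)$ must be irreducible, and Proposition
\ref{preducible} gives $\Lambda=0$ or $\Lambda'=0$.
\end{proof}

Comparing levels, we get:

\begin{coro}
An irreducible integrable $\hg$-module is finite-dimensional if and only if its
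level is zero, and it lies in $\CC$ if and only if its level is nonnegative.
\end{coro}

\section{Irreducible integrable modules for the extended affine Lie algebra}

In this section we deduce the classification for $\tg=\hg\oplus\C\dd$, where
$[\dd,a(n)]=na(n)$ and $[\dd,\kk]=0$. As in \cite{K1}, a $\tg$-module is
{\em integrable} if it is an integrable $\hg$-module on which $\dd$ is
diagonalizable. Its weight spaces may have infinite dimension.

We make $L^{\pm}(\Lambda)$ a $\tg$-module by letting $\dd$ kill $v^{\pm}$. For
an irreducible evaluation module $U$ and $\beta\in\C$, let
$L_{\beta}(U)=U\otimes\C[y,y^{-1}]$ be the $\tg$-module of level zero with
$$a(m)(u\otimes y^{n})=a(m)u\otimes y^{m+n},\qquad
\dd(u\otimes y^{n})=(\beta+n)u\otimes y^{n}.$$
By an {\em irreducible loop module} we mean an irreducible $\tg$-submodule of
some $L_{\beta}(U)$. These modules are described in \cite{CP1}. When $U$ is
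trivial they are one-dimensional, and tensoring with them only adds a scalar to
$\dd$.

The proof below uses two familiar devices: the fact that high modes act on only
one tensor factor \cite{CP2}, and a shift of the loop degree by the degree in
the other factor (cf. \cite{Li}, Section 4, and \cite{GZ}).

\begin{thm}\label{tgraded}
Every irreducible integrable $\tg$-module is isomorphic to
$L^{\pm}(\Lambda)\otimes V$ for some dominant integral $\Lambda$ and some
irreducible loop module $V$.
\end{thm}

\begin{proof}
Let $X$ be such a module. Its decomposition into eigenspaces of $\dd$ has the
form $X=\bigoplus_{n\in\Z}X(\beta+n)$ for some $\beta\in\C$. Any nonzero
eigenvector of $\dd$ generates $X$ over $\hg$. So, as a $\hg$-module, $X$ has
an irreducible quotient. By Theorem \ref{tmain}, there is a nonzero
$\hg$-homomorphism $\phi:X\to W\otimes U$, where $W=L^{\pm}(\Lambda)$ and
$U=U_{1}(z_{1})\otimes\cdots\otimes U_{r}(z_{r})$. The automorphism $\sigma$
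extends to $\tg$ by $\dd\mapsto-\dd$, and twisting by it preserves the family
of irreducible loop modules. So we may assume that $W=L^{+}(\Lambda)$.

Let $\phi_{j}(v)$ be the component of $\phi(v)$ in $W(j)\otimes U$, where
$W(j)$ is the eigenspace of $\dd$ with eigenvalue $j$. We have
$$\phi_{j}(a(m)v)=(a(m)\otimes1)\phi_{j-m}(v)+(1\otimes a(m))\phi_{j}(v).$$
Hence the formula
$$v\mapsto\sum_{j}\phi_{j}(v)\otimes y^{n-j}\qquad(v\in X(\beta+n))$$
defines a nonzero $\tg$-homomorphism $X\to W\otimes L_{\beta}(U)$. We identify
$X$ with its image. If $r=0$, then $W\otimes L_{\beta}(U)$ is the direct sum of
the irreducible modules $W\otimes\C y^{n}$, and we are done. Assume that
$r\ge1$.

We first show that $y^{p}X=X$ for some $p\ge1$. Choose a finite-dimensional
subspace $W'\subset W$ with $X\cap(W'\otimes L_{\beta}(U))\ne0$, and choose
$N\ge1$ such that $\g\otimes t^{N}\C[t]$ kills $W'$. The algebra
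$\n_{+}\otimes t^{N}\C[t]$ acts on $W'\otimes L_{\beta}(U)$ through the second
factor, and it acts nilpotently since $U$ has finitely many weights. So it
kills a nonzero $v\in X\cap(W'\otimes L_{\beta}(U))$. As the $z_{i}$ are
distinct and nonzero, this forces $v\in W'\otimes u_{+}\otimes\C[y,y^{-1}]$,
where $u_{+}$ is the tensor product of highest weight vectors of the $U_{i}$.
If $\lambda_{i}$ is the highest weight of $U_{i}$, then
$$a(p)v=\Big(\sum_{i=1}^{r}z_{i}^{p}\lambda_{i}(a)\Big)y^{p}v
\quad\mbox{for }a\in\h,\ p\ge N.$$
By the Vandermonde determinant, the scalar is nonzero for some $a$ and $p$. For
this $p$, the irreducible $\tg$-submodules $X$ and $y^{p}X$ both contain
$y^{p}v$, so they are equal.

Now let $v\in X$, $a\in\g$ and $m\in\Z$ be arbitrary. Choose $J\ge0$ such that
$a(m+jp)\otimes1$ kills $v$ for all $j\ge J$. Choose a polynomial
$g(T)=\sum_{j\ge J}g_{j}T^{j}$ with $g(z_{i}^{p})=1$ for all $i$. Then, in
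$W\otimes L_{\beta}(U)$,
$$(1\otimes a(m))v=\sum_{j\ge J}g_{j}\,y^{-jp}\,a(m+jp)v\in X.$$
Thus $X$ is stable under the action of $\hg$ on each of the two factors
separately. By Remark \ref{rfacts}(d), $X=W\otimes V$ for a $\hg$-submodule $V$
of $L_{\beta}(U)$. Since $X$ is stable under $\dd$, so is $V$. Since $X$ is an
irreducible $\tg$-module, so is $V$.
\end{proof}

\begin{rem}
The module $L^{\pm}(\Lambda)\otimes V$ is irreducible if $\Lambda=0$ or
$\dim V=1$. These are the cases with finite-dimensional weight spaces, which
appear in \cite{C} and \cite{CP1}. In the other cases it may be reducible.
Sufficient conditions for irreducibility were found in \cite{CP2}, and a
necessary and sufficient condition is given in \cite{GZ} (Theorem 7.9 of the
arXiv version). Theorem \ref{tgraded} shows that there are no irreducible
integrable $\tg$-modules beyond those of these papers and their twists by
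$\sigma$.
\end{rem}

\end{document}
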